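\documentclass{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{amsthm,thm-restate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim*}{Claim}
\newenvironment{claimproof}{\begin{proof}[Proof of the Claim]}{\end{proof}}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\tww}{tww}
\DeclareMathOperator{\score}{score}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\title{Explicit cubic graphs of unbounded twin-width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Cubic graphs have unbounded twin-width because there are too many of them.
This counting argument does not exhibit any graph, and constructing an explicit family of cubic graphs of unbounded twin-width has remained an open problem.

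We give such a family.
For odd $N$, take the pairs $(p,q)$ of polynomials over $\F_2$ modulo $t^N-1$, join $(p,q)$ to $(p+1,q)$, $(tp,q)$, $(p^2,q)$, $(q,p)$ and $(p+q',q)$, and replace every vertex by a cycle of length ten.
We prove that the twin-width of the resulting cubic graphs tends to infinity with~$N$, although the rate that we obtain is very slow.
The proof does not count graphs. It shows by entropy inequalities that no balanced partition of the pairs is approximately preserved by all five maps.
As a consequence, the same graphs have unbounded queue number.
\end{abstract}

\section{Introduction}
Twin-width was introduced in~\cite{tww1} and measures how faithfully a graph can be coarsened, one step at a time.
Starting from singletons, one repeatedly merges two sets of vertices until a single set is left.
Two sets are in conflict if there are both edges and non-edges between them.
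The \emph{twin-width} $\tww(G)$ is the least $D$ for which the merges can be arranged such that no set is ever in conflict with more than $D$ others.

Many classes have bounded twin-width, among them proper minor-closed classes, classes of bounded clique-width, and classes of bounded queue number or stack number~\cite{tww1,tww2}.
The cubic graphs are the most basic exception.
For every $D$, only $n!\,2^{O(n)}$ labelled graphs of order $n$ have twin-width at most~$D$, and there are more cubic graphs than that~\cite{tww2}.
In fact, a random cubic graph of order $n$ has twin-width $n^{1/4+o(1)}$~\cite{HNST}.

\subparagraph*{Motivation.}
There are many ways to bound twin-width from above.
For instance, Heinrich and Ra{\ss}mann~\cite{HR} bound the twin-width of a graph in terms of its highly connected components.
For lower bounds on concrete graphs there are far fewer tools.
The arguments for Paley graphs~\cite{AHKO}, for subdivided cliques~\cite{tww2} and for graphs of small tree-width~\cite{BD} all rely on vertices of large degree.
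For bounded degree, every proof of unbounded twin-width that we are aware of comes down to counting graphs.

Finding an explicit family of subcubic graphs of unbounded twin-width is therefore a well-known open problem.
The survey~\cite{Pil} poses it as a test case for the development of lower bound techniques, and Heinrich, Ihringer, Ra{\ss}mann and Volk~\cite{HIRV} point out that no explicit cubic graph of twin-width greater than~$4$ is known.
The usual substitutes for random graphs do not help.
There are cubic expanders of twin-width at most~$6$~\cite{tww2}, and several classical algebraic expanders have bounded twin-width as well, see Remark~\ref{rem:classical}.

The word \emph{explicit} needs a comment.
The disjoint union of all cubic graphs of a given order is easy to compute, and by~\cite{HNST} its twin-width is $(\log n)^{1/4-o(1)}$ in terms of its own order~$n$.
This only restates the counting argument.
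The problem asks for graphs given in closed form, together with an argument about these particular graphs.

\subparagraph*{Our results.}
Let $N\geq 3$ be odd.
Let $P_N$ be the set of polynomials over $\F_2$ in the variable $t$ of degree less than $N$, with multiplication modulo $t^N-1$.
On $X_N\coloneqq P_N\times P_N$ we consider the five maps
\begin{gather*}
g_0(p,q)=(p+1,q),\qquad g_1(p,q)=(tp,q),\qquad g_2(p,q)=(p^2,q),\\
g_3(p,q)=(q,p),\qquad g_4(p,q)=(p+q',q),
\end{gather*}
where $q'$ is the formal derivative of $q$.
All of them are affine bijections of the $\F_2$-vector space $X_N$.

Let $A_N$ be the graph on $X_N$ which joins $x$ to $g_i(x)$ whenever these are distinct.
It has maximum degree at most~$7$.
Let $G_N$ be the graph on $X_N\times\Z_{10}$ with the edges
\[
\{(x,i),(x,i+1)\}\ \text{ for } i\in\Z_{10}
\qquad\text{and}\qquad
\{(x,i),(g_i(x),i+5)\}\ \text{ for } 0\leq i\leq 4.
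\]
This is a simple cubic graph of order $10\cdot 4^N$, and the neighbors of a vertex can be computed with $O(N)$ bit operations.
We prove that these graphs solve the problem above.

\begin{restatable}{theorem}{Main}\label{thm:main}
There is a constant $c>0$ such that for all sufficiently large odd $N$, both $A_N$ and the cubic graph $G_N$ have twin-width at least
\[(\log N)^{c/\log\log\log N}.\]
In particular, $\tww(G_N)$ tends to infinity.
\end{restatable}

This rate is slower than that of the exhaustive union, and far below that of random cubic graphs.
What is new is the closed form of the graphs and the method of proof.

We derive Theorem~\ref{thm:main} from a statement about a single partition.
Let $x$ be uniformly distributed on $X_N$ and let $H$ denote Shannon entropy.
We call a function $Z$ on $X_N$ \emph{balanced} if it takes at most $11\cdot 2^{N/24}$ values and $H(Z(x))\geq N/24-2$.
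The \emph{displacement} of $Z$ under a permutation $g$ of $X_N$ is
\[\delta_Z(g)\coloneqq H\bigl(Z(g(x))\mid Z(x)\bigr).\]
It is the average number of bits needed to find the class of $g(x)$ when the class of $x$ is known.

\begin{restatable}{theorem}{Displacement}\label{thm:displacement}
There is a constant $c>0$ such that for all sufficiently large odd $N$, every balanced function $Z$ on $X_N$ satisfies
\[\max_{0\leq i\leq 4}\delta_Z(g_i)>c\,\frac{\log\log N}{\log\log\log N}.\]
\end{restatable}

Wood~\cite{Wood} proved, again by counting, that graphs of bounded degree have unbounded queue number.
Since classes of bounded queue number or bounded stack number have bounded twin-width~\cite{tww2}, Theorem~\ref{thm:main} gives explicit examples.

\begin{corollary}
The cubic graphs $G_N$ have unbounded queue number and unbounded stack number.
\end{corollary}

\subparagraph*{Using the vertex as a source of randomness.}
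Think of $p$ and $q$ as two tapes of bits, and call an interval of positions a \emph{window}.
Suppose that $Z$ is balanced and has small displacement under all five maps.
We show three things.
First, $Z$ depends substantially on short windows of~$p$.
Second, $Z$ reveals almost nothing about short windows of~$q$.
Third, for a suitable length~$d$, the effect on $Z$ of any change to the first $d$ bits of $p$ can, on average, be predicted well from a short record~$R$.

Since $R$ is short, there is a window $L$ of $q$ of length $d$ about which $R$ reveals almost nothing.
Now add $L$ to the first $d$ bits of $p$.
This takes few applications of the five maps, so it hardly changes~$Z$.
But from the point of view of $R$ it replaces these bits by fresh random bits, so it changes $Z$ a lot.
This is the contradiction.

\subparagraph*{Further related work.}
There are finitely generated groups whose Cayley graphs have infinite twin-width~\cite{tww7}. The proof embeds graphs which are found by counting.
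Explicit graphs of bounded degree and unbounded stack number were given in~\cite{EHMNSW}, but these have bounded twin-width.

Several of our steps adapt ideas from other areas.
Lemma~\ref{lem:xor} uses Levin's proof of the XOR lemma, see~\cite{GNW}, and the analysis of extractors by next-bit predictors~\cite{Trevisan,TZS}.
That a short record cannot know much about a long random string is the principle behind the generator of~\cite{NZ}.
Shifts were used to rule out almost invariant subspaces in~\cite{DS}.
Our choice of the length $d$ is a pigeonhole argument over scales as in coarse differentiation, see~\cite{LR}.

\subparagraph*{Organization of the paper.}
Section~\ref{sec:prelims} fixes notation and recalls the facts about entropy that we need.
In Section~\ref{sec:displacement} we pass from contraction sequences to balanced functions and find further maps of small displacement.
Section~\ref{sec:lower} carries out the three steps above and proves both theorems.

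\section{Preliminaries}\label{sec:prelims}
All logarithms have base~$2$.
For integers $a\leq b$ we write $[a,b)$ for $\{a,\dots,b-1\}$.

\subparagraph*{Graphs and twin-width.}
Graphs are finite and simple, and $|G|$ is the order of $G$.
Two disjoint sets of vertices are \emph{adjacent} if some edge joins them, and \emph{homogeneous} if all or none of the possible edges between them are present.
A \emph{contraction sequence} of $G$ is a sequence of partitions of $V(G)$ which starts with singletons, ends with one part, and merges two parts in each step.
Its \emph{width} is the least $D$ such that in each of the partitions, every part is homogeneous to all but at most $D$ other parts.
The \emph{twin-width} of $G$ is the minimum width of a contraction sequence.

If $G$ has maximum degree $\Delta$, then a part is completely joined to at most $\Delta$ other parts.
Hence, in a contraction sequence of width $D$, every part is adjacent to at most $D+\Delta$ other parts.

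\begin{remark}[Affine maps in bounded dimension]\label{rem:classical}
The dimension of $X_N$ grows with $N$, and for integer affine maps this cannot be avoided.
Fix a finite set $S$ of affine bijections of $\Z^r$ which is closed under inverses, and let $a\in\mathbb{N}$ bound the absolute row sums of their matrices.
Consider the graph which $S$ defines on $(\Z/n\Z)^r$.
Cut the circle $\mathbb{R}/n\Z$ into $2^j$ equal half-open arcs, and let $\mathcal{P}_j$ partition the vertices according to the products of these arcs.
Every map in $S$ sends a part of $\mathcal{P}_j$ into at most $(a+2)^r$ parts of $\mathcal{P}_j$.
Passing from each $\mathcal{P}_{j+1}$ to $\mathcal{P}_j$ by single merges thus gives a contraction sequence of width at most $2^r(|S|(a+2)^r+1)$, independently of $n$.
This covers the expanders of Margulis~\cite{Margulis}.
It also covers the Cayley graphs of $\mathrm{SL}_k(\Z/n\Z)$ with respect to fixed integer generators, which are induced subgraphs of such graphs with $r=k^2$.
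\end{remark}

\subparagraph*{Polynomials and windows.}
We identify $p\in P_N$ with its sequence of coefficients $(p_0,\dots,p_{N-1})$.
Multiplication by $t$ rotates this sequence.
Squaring moves the coefficient at position $i$ to position $2i \bmod N$, and is a ring automorphism because $N$ is odd.
Let $V_d$ be the set of polynomials of degree less than $d$.
We identify the \emph{window} $p_{[a,a+d)}=(p_a,\dots,p_{a+d-1})$ with the polynomial $\sum_{i<d}p_{a+i}t^i\in V_d$.
For $x=(p,q)$ and $v\in P_N$ we set $x+v\coloneqq(p+v,q)$.

\subparagraph*{Entropy.}
We write $H(U\mid V)$ for conditional entropy and $I(U;V\mid W)$ for conditional mutual information, and refer to~\cite{CT} for the basics.
Besides the chain rule and the fact that conditioning does not increase entropy, we use
\begin{align}
H(U\mid W)&\leq H(U\mid V)+H(V\mid W),\label{eq:triangle}\\
H(U,V,W)+H(U)&\leq H(U,V)+H(U,W).\label{eq:submodular}
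\end{align}
If $U$ is independent of $(V,W)$, then every random variable $Y$ satisfies
\begin{equation}\label{eq:independent}
I(Y;U\mid V)\leq I(Y;U\mid V,W),
\end{equation}
since the two sides are $H(U)-H(U\mid Y,V)$ and $H(U)-H(U\mid Y,V,W)$.
By the chain rule it follows that for independent $U_1,\dots,U_r$,
\begin{equation}\label{eq:superadditive}
I(Y;U_1)+\dots+I(Y;U_r)\leq I(Y;U_1,\dots,U_r).
\end{equation}
A bit which is $1$ with probability $\lambda$ has entropy at least $4\lambda(1-\lambda)$.
Hence, if $U$ is a random bit and $\varphi\coloneqq\E[(-1)^U\mid V]$, then
\begin{equation}\label{eq:bit}
1-H(U\mid V)\leq \E[\varphi^2]=\E[\varphi\cdot(-1)^U].
\end{equation}
Finally, we use Azuma's inequality in the following form: the average of $n$ martingale differences with values in $[-1,1]$ has absolute value greater than $1/2$ with probability at most $2e^{-n/8}$.

\section{From twin-width to displacement}\label{sec:displacement}
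From now on, $x=(p,q)$ is uniformly distributed on $X_N$.
We write $gx$ for $g(x)$.
Inside entropies we abbreviate $Z(x)$ to $Z$, and we write $\delta$ for $\delta_Z$.

\subsection{Balanced partitions}
The parts in a contraction sequence may have very different sizes.
We even them out by the usual device of setting vertices aside once enough of them have been merged.

\begin{lemma}\label{lem:partition}
Let $G$ be a graph of maximum degree at most $\Delta$ and twin-width at most $D$, and let $k\geq 2$ be an integer.
Then $V(G)$ has a partition $\mathcal{Q}$ into at most $|G|/k+1$ classes, each of size less than $2k$, such that at most $(2D+2\Delta+1)|\mathcal{Q}|$ ordered pairs of classes are equal or adjacent.
\end{lemma}
\begin{proof}
We follow a contraction sequence of width at most $D$ and maintain in every part an \emph{active} subset of size less than $k$.
Initially, each singleton is its own active subset.
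When two parts are merged, let $U$ be the union of their active subsets.
If $|U|<k$, then $U$ is the active subset of the new part.
Otherwise, we add $U$ to $\mathcal{Q}$ and let the active subset of the new part be empty.
At the end we add the remaining active subset to $\mathcal{Q}$ if it is non-empty.
All classes have size less than $2k$, and all but the last have size at least~$k$.

Consider the moment at which a class $U$ is added, and let $P$ be the part containing $U$.
All vertices of later classes lie in the active subsets of the other parts, and each of these subsets will end up inside a single class.
Since $P$ is adjacent to at most $D+\Delta$ parts, $U$ is adjacent to at most $D+\Delta$ later classes.
Thus there are at most $(D+\Delta)|\mathcal{Q}|$ unordered pairs of adjacent classes.
\end{proof}

\begin{lemma}\label{lem:reduction}
If $A_N$ or $G_N$ has twin-width at most $D$, then there is a balanced function $Z$ on $X_N$ with $\delta_Z(g_i)\leq 6\log\bigl(44(2D+15)\bigr)$ for all $i$.
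\end{lemma}
\begin{proof}
We apply Lemma~\ref{lem:partition} with $\Delta=7$ and $k=\lceil 2^{2N-N/24}\rceil$.
Both graphs have at most $10\cdot 4^N$ vertices, so there are at most $11\cdot 2^{N/24}$ classes.
Set $K_0\coloneqq\log(44(2D+15))$.

Let $y$ be a random vertex which is uniformly distributed on some set of $4^N$ vertices.
It lies in any given class with probability at most $2k/4^N\leq 4\cdot 2^{-N/24}$, so its class has entropy at least $N/24-2$.
If $\tilde y$ is a random vertex which is always equal or adjacent to $y$, then the pair of classes of $y$ and $\tilde y$ takes at most $11(2D+15)2^{N/24}$ values.
Hence the class of $\tilde y$, given the class of $y$, has entropy at most~$K_0$.

For $A_N$, let $Z(x)$ be the class of $x$. Then $Z$ is balanced and $\delta(g_i)\leq K_0$.
For $G_N$, let $Z(x)$ be the class of $(x,0)$, which again is balanced.
The walk
\[(x,0),\ \dots,\ (x,i),\ (g_ix,i+5),\ \dots,\ (g_ix,9),\ (g_ix,0)\]
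has six edges, and each of its vertices is uniformly distributed on a set $X_N\times\{j\}$.
By~\eqref{eq:triangle} we obtain $\delta(g_i)\leq 6K_0$.
\end{proof}

\subsection{Maps of small displacement}
The displacement behaves like a length function, and it controls how much conditional entropies change under a permutation.

\begin{lemma}\label{lem:length}
Let $Z$ and $F$ be functions on $X_N$, and let $g$ and $h$ be permutations of $X_N$. Then
\begin{enumerate}
\item $H(Z(gx)\mid Z(hx))=\delta(gh^{-1})$,\quad $\delta(g^{-1})=\delta(g)$,\quad and\quad $\delta(gh)\leq\delta(g)+\delta(h)$,
\item $\bigl|H(Z\mid F(gx))-H(Z\mid F(x))\bigr|=\bigl|I(Z;F(gx))-I(Z;F(x))\bigr|\leq\delta(g)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first equality holds because $hx$ is uniformly distributed.
Since $Z(gx)$ and $Z(x)$ have the same entropy, $\delta(g)=H(Z(x)\mid Z(gx))=\delta(g^{-1})$.
The inequality for $gh$ is~\eqref{eq:triangle} with $V=Z(hx)$.
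For the second statement, note that $H(Z(x)\mid F(x))=H(Z(gx)\mid F(gx))$.
By~\eqref{eq:triangle}, the right-hand side differs from $H(Z(x)\mid F(gx))$ by at most $\delta(g)$.
\end{proof}

We need three kinds of maps: \emph{rotations}, \emph{translations} and \emph{window additions}. They are given by
\[
\rho_a(p,q)=(t^ap,q),\qquad
\tau_v(p,q)=(p+v,q),\qquad
\sigma_{b,m}(p,q)=(p+q_{[b,b+m)},q).
\]
The main point of the next lemma is that adding a whole window costs only logarithmically much.

\begin{lemma}\label{lem:cheap}
There is an absolute constant $C\geq 1$ with the following property.
If $\delta(g_i)\leq K$ for all $i$, then
\begin{enumerate}
\item $\delta(g)\leq CK\log(|a|+2)$ whenever $g$ multiplies $p$ or $q$ by $t^a$,
\item $\delta(\tau_v)\leq 3Ks$ for all $v\in V_s$,
\item $\delta(\sigma_{b,m})\leq CK\log(b+m)$ whenever $m\geq 2$ is even and $0\leq b\leq N-m$.
\end{enumerate}
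\end{lemma}
\begin{proof}
By Lemma~\ref{lem:length} it suffices to write the maps as short words in $g_0,\dots,g_4$ and their inverses.

We have $\rho_{2a}=g_2\rho_ag_2^{-1}$ and $\rho_{2a+1}=g_1\rho_{2a}$.
Hence $\rho_a$ is a word of length $O(\log(|a|+2))$, and conjugating by $g_3$ gives the rotations of $q$.
For $v\in V_s$, the word
\[\tau_v=g_0^{v_0}\,g_1\,g_0^{v_1}\,g_1\cdots g_1\,g_0^{v_{s-1}}\,g_1^{-(s-1)}\]
has length at most $3s$.

For a set $S\subseteq\Z_N$ of positions, let $\alpha_S$ be the map which adds $q_i$ to $p_i$ for all $i\in S$.
Let $S=\{1,3,\dots,N-2\}$.
Since $tq'=\sum_{i\in S}q_it^i$, we have $\alpha_S=g_1g_4g_1^{-1}$.
Conjugating by the rotation of both $p$ and $q$ by $m$ gives $\alpha_{S+m}$.
As $m$ is even and $N$ is odd,
\[S+m=\{m+1,m+3,\dots,N-2\}\cup\{0,2,\dots,m-2\}.\]
So the symmetric difference of $S$ and $S+m$ is $[0,m)$, and $\sigma_{0,m}=\alpha_S\alpha_{S+m}$.
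Finally, $\sigma_{b,m}$ is obtained by multiplying $q$ by $t^{-b}$, applying $\sigma_{0,m}$, and multiplying $q$ by $t^b$.
This is a word of length $O(\log(b+m))$.
\end{proof}

\section{A lower bound on the displacement}\label{sec:lower}
Throughout this section, $Z$ is a balanced function on $X_N$ with $\delta(g_i)\leq K$ for all $i$, where $1\leq K\leq\log N$.
We let $C$ be the constant of Lemma~\ref{lem:cheap} and fix $\eps\coloneqq 1/1000$.
We assume that $N$ is larger than some absolute constant.

We will twice move between scales by repeated doubling.
The errors are then summed by
\begin{equation}\label{eq:errors}
\sum_{i\geq 0}\frac{\log(2^id+2)}{2^{i+1}d}
\leq\sum_{i\geq 0}\frac{i+1+\log d}{2^{i+1}d}
=\frac{2+\log d}{d}\leq\frac{3\log d}{d}\qquad\text{for } d\geq 2.
\end{equation}

\subsection{The function depends on short windows}
For a set $S$ of some of the $2N$ bits of $x$, let $h(S)$ be the entropy of $Z$ given all bits outside of $S$.
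Clearly, $h$ is monotone.
Let $h_d$ be its value on the first $d$ bits of $p$, that is,
\[h_d\coloneqq H(Z\mid q,\,p_{[d,N)}).\]

\begin{lemma}\label{lem:influence}
For every power of two $d$ with $2\leq d<N$,
\[h_d\geq d/100-3CK\log d.\]
\end{lemma}
\begin{proof}
We first check that $h(S\cup S')\leq h(S)+h(S')$.
By monotonicity we may assume that $S$ and $S'$ are disjoint.
Let $y$ consist of the bits outside of $S\cup S'$, and let $x_S$ and $x_{S'}$ be the bits in $S$ and $S'$.
By~\eqref{eq:independent},
\[h(S\cup S')=I(Z;x_S\mid y)+h(S')\leq I(Z;x_S\mid y,x_{S'})+h(S')=h(S)+h(S').\]
By Lemmas~\ref{lem:length} and~\ref{lem:cheap}, the value of $h$ on the window $[a,a+d)$ of $p$ is at most $h_d+CK\log(a+2)$.
In particular, if $2d<N$, then
\begin{equation}\label{eq:doubling}
\frac{h_{2d}}{2d}\leq\frac{h_d}{d}+CK\,\frac{\log(d+2)}{2d}.
\end{equation}

Let $d^*$ be the largest power of two below $N$.
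Two windows of length $d^*$ cover $p$, and by Lemma~\ref{lem:length} for $g_3$, the values of $h$ on all of $p$ and on all of $q$ differ by at most $K$.
Hence
\[N/24-2\leq H(Z)\leq 4h_{d^*}+2CK\log(N+2)+K.\]
As $K\leq\log N$ and $N$ is large, this gives $h_{d^*}\geq N/100\geq d^*/100$.
The lemma follows by applying~\eqref{eq:doubling} to $d,2d,\dots,d^*/2$ and using~\eqref{eq:errors}.
\end{proof}

\subsection{The function reveals little about short windows}
The size of the range of $Z$ only shows that $Z$ reveals at most about a $1/24$ fraction of a typical window.
This is not small enough compared to Lemma~\ref{lem:influence}.
We improve it by adding up several windows.
The next lemma does not involve the five maps.

\begin{lemma}\label{lem:xor}
Let $m\leq\sqrt N$, and let $Y$ be a function of $x$ which takes at most $2^{N/12}$ values.
Then there are $b_1,\dots,b_{12}\in\{0,\dots,N-m\}$ such that $L\coloneqq\sum_{i=1}^{12}q_{[b_i,b_i+m)}$ satisfies
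\[H(L\mid Y)\geq(1-\eps/2)m.\]
\end{lemma}
\begin{proof}
Set $B\coloneqq\{0,\dots,N-m\}$.
For $\bar b\in B^{12}$ let $L^{\bar b}$ be the corresponding sum of windows.
By the chain rule it suffices to show, for every fixed $j\in[0,m)$, that
\begin{equation}\label{eq:nextbit}
\frac{1}{|B|^{12}}\sum_{\bar b\in B^{12}}\Bigl(1-H\bigl(L^{\bar b}_j\mid Y,L^{\bar b}_{[0,j)}\bigr)\Bigr)\leq\eps/2.
\end{equation}

Let $\Omega\coloneqq B\times\F_2^j$.
For $b\in B$ we set $\omega_b\coloneqq(b,q_{[b,b+j)})\in\Omega$ and $\chi_b\coloneqq(-1)^{q_{b+j}}$.
The \emph{score} of a function $\psi\colon\Omega^i\to[-1,1]$ is the following function of $q$:
\[\score(\psi)\coloneqq\frac{1}{|B|^i}\sum_{b_1,\dots,b_i\in B}\psi(\omega_{b_1},\dots,\omega_{b_i})\,\chi_{b_1}\cdots\chi_{b_i}.\]
The tuple $(\omega_{b_1},\dots,\omega_{b_{12}})$ determines $\bar b$ and $L^{\bar b}_{[0,j)}$.
So there are functions $\varphi_y\colon\Omega^{12}\to[-1,1]$, one for each value $y$ of $Y$, such that for all $\bar b$,
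\[\E\bigl[(-1)^{L^{\bar b}_j}\mid Y,L^{\bar b}_{[0,j)}\bigr]=\varphi_Y(\omega_{b_1},\dots,\omega_{b_{12}}).\]
By~\eqref{eq:bit}, the left-hand side of~\eqref{eq:nextbit} is at most $\E[\score(\varphi_Y)]$.

For $0\leq i\leq 12$, let $\Psi_i$ be the set of functions on $\Omega^i$ which arise from some $\varphi_y$ by fixing the first $12-i$ arguments.
Set $T\coloneqq 2^{30}$, and define $\beta_0\coloneqq 1$ and $\beta_i\coloneqq\beta_{i-1}/2+T^{-1/2}$.
Given $i\geq 1$, a function $\psi\in\Psi_i$, tuples $\bar\omega^1,\dots,\bar\omega^T\in\Omega^{i-1}$ and signs $e_1,\dots,e_T$, consider the function
\begin{equation}\label{eq:predictor}
\omega\longmapsto\frac1T\sum_{k=1}^Te_k\,\psi(\omega,\bar\omega^k)
\end{equation}
on $\Omega$.
We truncate it to the interval $[-\beta_{i-1},\beta_{i-1}]$, divide by $\beta_{i-1}$, and call the result a \emph{predictor}.
The set of predictors does not depend on $q$.
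As $|\Omega|\leq N2^{\sqrt N}$, their number is at most $2^{N/12+o(N)}\leq 2^{N/8}$.

For a fixed predictor $\theta$, the terms $\theta(\omega_b)\chi_b$ for $b=0,1,\dots,N-m$ are martingale differences.
Indeed, $\omega_b$ and all earlier terms are determined by $q_{[0,b+j)}$, and $\chi_b$ is a uniform sign independent of it.
We call $q$ \emph{good} if $|\score(\theta)|\leq 1/2$ for all predictors $\theta$.
Since $|B|\geq 0.9N$, Azuma's inequality shows that $q$ fails to be good with probability at most $2^{N/8}\cdot 2e^{-0.9N/8}=o(1)$.

\begin{claim*}
If $q$ is good, then $|\score(\psi)|\leq\beta_i$ for all $0\leq i\leq 12$ and $\psi\in\Psi_i$.
\end{claim*}
\begin{claimproof}
We fix a good $q$ and proceed by induction on $i$. The case $i=0$ is trivial.
Let $i\geq 1$ and $\psi\in\Psi_i$.
For $\omega\in\Omega$ set $\theta^*(\omega)\coloneqq\score(\psi(\omega,\cdot))$.
Then $|\theta^*(\omega)|\leq\beta_{i-1}$ by induction, and $\score(\psi)=\score(\theta^*)$.

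Choose $T$ tuples $(b_2,\dots,b_i)\in B^{i-1}$ independently and uniformly.
Let $\tilde\theta$ be the function~\eqref{eq:predictor} given by the corresponding tuples $(\omega_{b_2},\dots,\omega_{b_i})$ and signs $\chi_{b_2}\cdots\chi_{b_i}$.
For each $\omega$, the value $\tilde\theta(\omega)$ is an average of $T$ independent variables in $[-1,1]$ with mean $\theta^*(\omega)$.
So its expected distance from $\theta^*(\omega)$ is at most $T^{-1/2}$, and for some choice of the tuples,
\[\frac{1}{|B|}\sum_{b\in B}\bigl|\tilde\theta(\omega_b)-\theta^*(\omega_b)\bigr|\leq T^{-1/2}.\]
Truncating $\tilde\theta$ to $[-\beta_{i-1},\beta_{i-1}]$ does not increase any of these distances.
Hence the resulting predictor $\theta$ satisfies
$|\score(\psi)|\leq\beta_{i-1}|\score(\theta)|+T^{-1/2}\leq\beta_i$.
\end{claimproof}

The claim applies to all functions $\varphi_y$ at once. Therefore
\[\E[\score(\varphi_Y)]\leq\beta_{12}+o(1)\leq 2^{-12}+2^{-14}+o(1)\leq\eps/2,\]
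which proves~\eqref{eq:nextbit}.
\end{proof}

Since window additions have small displacement, what holds for a sum of windows also holds for a single window.

\begin{lemma}\label{lem:information}
For every power of two $m$ with $2\leq m\leq\sqrt N$,
\[I(Z;q_{[0,m)})\leq\eps m+3CK\log m.\]
\end{lemma}
\begin{proof}
Write $\iota_m\coloneqq I(Z;q_{[0,m)})$.
First let $m=m^*$ be the largest power of two which is at most $\sqrt N$.
The pair $Y\coloneqq(Z,p_{[0,m)})$ takes at most $11\cdot 2^{N/24+\sqrt N}\leq 2^{N/12}$ values.
Let $b_1,\dots,b_{12}$ and $L$ be given by Lemma~\ref{lem:xor}. Then
\[I(Z;p_{[0,m)}+L)\leq m-H(p_{[0,m)}+L\mid Y)=m-H(L\mid Y)\leq\eps m/2.\]
The map $\sigma_{b_1,m}\cdots\sigma_{b_{12},m}$ replaces $p_{[0,m)}$ by $p_{[0,m)}+L$, and its displacement is at most $12CK\log N$.
Applying Lemma~\ref{lem:length} to this map and to $g_3$ yields
\[\iota_{m^*}\leq\eps m^*/2+12CK\log N+K\leq\eps m^*,\]
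where we used that $K\leq\log N$ and $m^*>\sqrt N/2$.

Now let $m<m^*$.
By Lemmas~\ref{lem:length} and~\ref{lem:cheap} we have $I(Z;q_{[m,2m)})\geq\iota_m-CK\log(m+2)$.
Together with~\eqref{eq:superadditive} this gives
\[\frac{\iota_m}{m}\leq\frac{\iota_{2m}}{2m}+CK\,\frac{\log(m+2)}{2m}.\]
We iterate this up to $m^*$ and use~\eqref{eq:errors}.
\end{proof}

\subsection{Predicting translations}
The displacement of a sum of translations is at most the sum of their displacements.
If this bound is nearly attained, then the effect of the sum is nearly determined by the effects of the summands.

\begin{lemma}\label{lem:prediction}
Let $v^1,\dots,v^n\in P_N$ and $v=v^1+\dots+v^n$. Then
\[H\bigl(Z(x+v)\mid Z(x+v^1),\dots,Z(x+v^n)\bigr)\leq\sum_{i=1}^n\delta(\tau_{v^i})-\delta(\tau_v).\]
\end{lemma}
\begin{proof}
Write $Z_u\coloneqq Z(x+u)$.
By Lemma~\ref{lem:length} and since the characteristic is~$2$, all $u,w\in P_N$ satisfy $H(Z_u,Z_w)=H(Z)+\delta(\tau_{u+w})$.
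From~\eqref{eq:submodular} we get
\[H(Z_{u+w},Z_u,Z_w)\leq H(Z_{u+w},Z_u)+H(Z_{u+w},Z_w)-H(Z)=H(Z)+\delta(\tau_w)+\delta(\tau_u),\]
and subtracting $H(Z_u,Z_w)$ gives
\[H(Z_{u+w}\mid Z_u,Z_w)\leq\delta(\tau_u)+\delta(\tau_w)-\delta(\tau_{u+w}).\]
Apply this with $u=v^1+\dots+v^{i-1}$ and $w=v^i$ for $i=2,\dots,n$.
By the chain rule, the sum of the left-hand sides bounds the entropy in the lemma, and the right-hand sides telescope.
\end{proof}

The next lemma makes precise that adding a window of $q$ acts like a random translation.

\begin{lemma}\label{lem:shear}
Let $d\geq 2$ be even and $0\leq b\leq N-d$.
Let $R$ be a function of $x$, and let $v$ be uniformly distributed on $V_d$ and independent of $x$. Then
\[h_d\leq 2H\bigl(Z(x+v)\mid R,v\bigr)+I(R;q_{[b,b+d)})+\delta(\sigma_{b,d}).\]
\end{lemma}
\begin{proof}
Set $L\coloneqq q_{[b,b+d)}$ and $w\coloneqq v+L$, as well as $Y\coloneqq Z(x+v)$ and $W\coloneqq Z(x+w)$.
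Since $L$ is a function of $x$, the pairs $(x,w)$ and $(x,v)$ have the same distribution. Hence
\[H(W\mid R,w)=H(Y\mid R,v).\]
Since $x+v$ is uniformly distributed and $x+w=\sigma_{b,d}(x+v)$, we have $H(W\mid Y)=\delta(\sigma_{b,d})$.
Moreover, each of $v$ and $w$ is uniform on $V_d$ and independent of $x$, so
\[I(v;w\mid R)=d-H(w\mid v,R)=d-H(L\mid R)=I(R;L).\]

Given $x$, the point $x+w$ is uniformly distributed among the points which agree with $x$ outside of the first $d$ bits of $p$.
Thus $h_d=H(W\mid x)\leq H(W\mid R)$.
We conclude that
\begin{align*}
h_d&\leq H(W\mid R,w)+I(W;w\mid R)\\
&\leq H(W\mid R,w)+I(v,Y,W;w\mid R)\\
&\leq H(W\mid R,w)+I(v;w\mid R)+H(Y\mid R,v)+H(W\mid Y)\\
&=2H(Y\mid R,v)+I(R;L)+\delta(\sigma_{b,d}).\qedhere
\end{align*}
\end{proof}

\subsection{Choosing the scale}
It remains to find a length $d$ and a record $R$ for which all three terms in Lemma~\ref{lem:shear} are small.

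\Displacement*
\begin{proof}
Suppose that $Z$ is balanced and that $\delta(g_i)\leq K\coloneqq c\log\log N/\log\log\log N$ for all $i$.
For large $N$ we have $1\leq K\leq\log N$, so the preceding lemmas apply.
Let $\Lambda$ be the least power of two which is at least $8CK/\eps$, and set $J\coloneqq\lceil 3K/\eps\rceil$.
Then $\log(8\Lambda^{J+2})=O(K\log(2K))$ with an absolute constant.
Hence we can fix $c>0$ such that for all large $N$,
\begin{equation}\label{eq:room}
8\Lambda^{J+2}\leq\log N.
\end{equation}

Let $f(s)$ be the average of $\delta(\tau_v)$ over all $v\in V_s$.
By Lemma~\ref{lem:cheap}, the ratio $f(s)/s$ always lies between $0$ and $3K$.
So among the lengths $\Lambda^2,\Lambda^3,\dots,\Lambda^{J+2}$ there are two consecutive ones, $s$ and $d=\Lambda s$, such that
\begin{equation}\label{eq:plateau}
\frac{f(s)}{s}-\frac{f(d)}{d}\leq\frac{3K}{J}\leq\eps.
\end{equation}
Set $m\coloneqq 4^sd$.
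We have $\Lambda\leq\sqrt s$, and thus $CK\leq\eps\sqrt s/8$ and $\log d\leq 2\log s\leq 2\sqrt s$.
This gives
\begin{equation}\label{eq:parameters}
CK\log d\leq\eps s/4,\qquad \log m\leq 3s,\qquad CK\log m\leq 3\eps d/8.
\end{equation}
In particular, $m\leq\sqrt N$ by~\eqref{eq:room}.

We split $[0,d)$ into $\Lambda$ blocks of length $s$.
Let $R$ be the tuple of all values $Z(x+u)$, where $u$ ranges over the polynomials supported in a single block.
These are the polynomials $u=t^{is}w$ with $0\leq i<\Lambda$ and $w\in V_s$.
Since $\tau_u=\rho_{is}\tau_w\rho_{is}^{-1}$ and $is+2\leq d$, Lemma~\ref{lem:cheap} and~\eqref{eq:parameters} show that
\begin{equation}\label{eq:block}
\delta(\tau_u)\leq\delta(\tau_w)+\eps s/2\leq 4Ks.
\end{equation}

We first show that $R$ predicts translations well.
Let $v$ be uniform on $V_d$ and independent of $x$.
We apply Lemma~\ref{lem:prediction} to the restrictions of $v$ to the $\Lambda$ blocks and average over $v$.
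By~\eqref{eq:block} and~\eqref{eq:plateau},
\[H\bigl(Z(x+v)\mid R,v\bigr)\leq\Lambda\bigl(f(s)+\eps s/2\bigr)-f(d)\leq 3\eps d/2.\]

Next we find a window about which $R$ reveals little.
The tuple $R$ has at most $\Lambda 2^s$ entries, so~\eqref{eq:block} gives
\[H(R\mid Z)\leq\Lambda 2^s\cdot 4Ks=4K2^{-s}m\leq\eps m,\]
as $2^s\geq\Lambda\geq 8K/\eps$.
By Lemma~\ref{lem:information} and~\eqref{eq:parameters},
\[I(R;q_{[0,m)})\leq I(Z;q_{[0,m)})+H(R\mid Z)\leq 3\eps m.\]
We split $[0,m)$ into $m/d$ windows of length $d$.
By~\eqref{eq:superadditive}, one of them, say $[b,b+d)$, satisfies
\[I(R;q_{[b,b+d)})\leq 3\eps d.\]
Since $b+d\leq m$, Lemma~\ref{lem:cheap} and~\eqref{eq:parameters} give $\delta(\sigma_{b,d})\leq\eps d$.

Inserting these three bounds into Lemma~\ref{lem:shear} yields $h_d\leq 7\eps d$.
On the other hand, Lemma~\ref{lem:influence} and~\eqref{eq:parameters} give $h_d\geq d/100-\eps d=9\eps d$.
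This is a contradiction.
\end{proof}

\Main*
\begin{proof}
Let $D$ be the twin-width of $A_N$ or of $G_N$, and let $c'$ be the constant of Theorem~\ref{thm:displacement}.
By Lemma~\ref{lem:reduction},
\[6\log\bigl(44(2D+15)\bigr)>c'\,\frac{\log\log N}{\log\log\log N}.\]
For large $N$ this implies the bound with $c=c'/7$.
\end{proof}

\section{Conclusion and further research}\label{sec:conclusion}
We gave a family of cubic graphs in closed form and proved that its twin-width is unbounded (Theorem~\ref{thm:main}).
The obstruction is that no balanced partition of $X_N$ is approximately preserved by five simple affine maps (Theorem~\ref{thm:displacement}).

Our bound is less than $\log\log n$ for graphs of order $n$, and we have no reason to believe that it is close to the truth.
The proof loses in two places.
The pigeonhole argument may have to pass through $\Theta(K)$ scales, and the record $R$ is exponentially long in the block length.
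We did not obtain explicit cubic graphs of twin-width $n^{\Omega(1)}$, or even of more than polylogarithmic twin-width, and we consider this the main remaining problem.
The graphs $G_N$ are candidates.

Our argument also uses that the window addition acts differently at different vertices.
It is therefore not clear how to adapt it to Cayley graphs, and it would be interesting to have a similarly direct proof that some finitely generated group has infinite twin-width.

\end{document}
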